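\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\pc}{\preccurlyeq}

\begin{document}
\title{Sharp non-uniqueness for the Leray-$\alpha$ model of Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the inviscid Leray-$\alpha$ model in $\R^3$, with no external force.
For every $s<1/2$ we construct an arbitrarily small initial velocity in $H^s$
with more than one weak solution satisfying the energy inequality.
The exponent is sharp: for $s>1/2$ such solutions are unique for short times.
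With the energy preserving transport noise of Barbato, Bessaih and Ferrario,
the same initial velocity has a unique solution in law.
This noise therefore restores a uniqueness which fails without it.
\end{abstract}

\section{Introduction}
In the Euler equations the velocity is transported by itself.
If the transporting field is smoothed, following Leray \cite{leray},
by the filter of \cite{CHOT}, one obtains the inviscid Leray-$\alpha$ model
\begin{equation}\label{LA}
\left\{\begin{array}{l}
\partial_t v+(u\cdot\nabla)v+\nabla p=0\\
v=(1-\alpha\Delta)u\\
\dv v=0
\end{array}\right.
\end{equation}
where $\alpha>0$. The energy $\int|v|^2$ is formally conserved,
and every initial velocity of finite energy has a global weak solution.

Barbato, Bessaih and Ferrario \cite{BBF} added to $u$ a Stratonovich noise,
smoothed by the same filter. On the three dimensional torus they proved that
solutions with controlled energy then become unique in law.
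They left open the uniqueness for \eqref{LA} itself, and with it the question
whether the noise improves the equation at all.
Local well posedness of \eqref{LA} is known in $H^1$ (see \cite{SW}),
and conditions for conservation of energy are given in \cite{BT}.
Convex integration has been applied to the related Euler-$\alpha$ equations \cite{BN},
but at a regularity where $v$ is only a distribution.
For \eqref{LA}, weak limits of solutions with bounded energy are again solutions,
which obstructs that method.
We know of no earlier example of non-uniqueness for \eqref{LA} with finite energy,
even with a force.

In this paper we answer the question in $\R^3$.
Uniqueness fails for some data in $H^s$, for every $s<1/2$ (Theorem \ref{main}).
It holds for short times, among all solutions with controlled energy,
for data in $H^s$ with $s>1/2$ (Theorem \ref{ws}).
The noise of \cite{BBF}, with any nonzero intensity, restores it in law
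(Theorem \ref{noise}).
Our example is axisymmetric, and we do not treat the torus.

The initial velocity contains infinitely many unstable rings, which shrink to a point
and become faster and faster. When a ring is destabilized, it excites the next larger one.
A perturbation can thus arrive from infinitely small scales in an arbitrarily short time.
Non-uniqueness by instability goes back to Vishik \cite{V} and to
Albritton, Bru\'e and Colombo \cite{ABC}, who use a force; the passage from a planar
vortex to a thin ring comes from \cite{ABC}.
Cascades of instabilities without force were recently constructed for the 2D Euler equations
by Coiculescu \cite{Co}, Choi \cite{Ch} and Hou, Qin, Song and Zhang \cite{HQSZ1}.
For the Navier-Stokes equations see \cite{HQSZ2} and the computer assisted proof in \cite{HWY}.
Our general scheme is closest to that of \cite{Co}.

Two difficulties are specific to \eqref{LA}.
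First, we know no smooth localized steady state in three dimensions.
We replace it by a background flow whose unstable modes are cancelled to high order,
in the spirit of the approximate solutions of \cite{Gr}.
Second, no vorticity is transported, and we have no regularity for a ring once it is destabilized.
Its later motion could cancel the signal that it has already sent.
We exclude this by a resonance. The time scales of consecutive rings have ratio $1-\eta$,
close to one. The linear phase of a ring then contributes $1/\eta$ to the signal,
whereas its whole later motion contributes $O(1)$.

Section 2 introduces the weighted spaces. Section 3 studies the linear model around one ring.
The background flow is built in Section 4, and the cascade in Section 5,
which contains the main result. Section 6 deals with the stochastic equation.
Uniqueness for $s>1/2$ is proved in the Appendix.

\section{Functional setting}
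Let $H$ be the space of divergence free fields in $L^2(\R^3)$, $P$ the projection onto $H$,
and $\|\cdot\|$ the $L^2$ norm. We set $K=(-\Delta)^{-1}$ and $\dv(a\otimes w)=\partial_i(a_iw)$.

\begin{definition}
An energy controlled weak solution of \eqref{LA} with datum $v_0\in H$
is a weakly continuous map $v:[0,\infty)\to H$ such that $\|v(t)\|\le\|v_0\|$ and
\[
\langle v(t),\phi\rangle=\langle v_0,\phi\rangle+\int_0^t\langle v,u\cdot\nabla\phi\rangle\,dt'
\]
for all $t\ge0$ and all divergence free $\phi\in C_c^\infty$.
\end{definition}

Let $\mathcal S$ be the class of divergence free fields which are odd in $x$
and axisymmetric without swirl. Denote by $r$ the distance from the axis.
For small $\delta>0$ set
\[
R=1/\delta,\qquad \Gamma=\{r=R,\ x_3=\pm R/\sqrt2\},\qquad d(x)=1+\operatorname{dist}(x,\Gamma).
\]
Given $\theta,\vartheta\in(0,1/4)$ and $r_0\in(0,R]$, put $\ell(x)=|x|+r_0$ and
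\[
h_X=\delta^{1/2}d^{3/2},\qquad h_Y=h_X(1+\delta d)^{1-\theta},\qquad
h_Z=h_Y\min(1,\delta\ell)^{\vartheta-1/2}.
\]
We define $\|w\|_{X^k}=\sum_{i\le k}\|h_Xd^i\nabla^iw\|$ and $X=X^0$,
and similarly $Y^k$, $Y$ and $Z$.
The norm $X$ is adapted to the rings, $Y$ measures the decay at infinity,
and $Z$ also controls the origin.
A statement written with $h$ and $\|\cdot\|_k$ holds for both $X^k$ and $Y^k$.
All constants are uniform in $\delta$ and $r_0$.
Those which involve only $X^k$ are independent of $\theta$ as well.

\begin{lem}\label{ell}
For $w\in\mathcal S$ and any tensor field $F$,
\begin{gather}
\textstyle\sum_{i\le k+2}\|hd^{i-2}\nabla^iKw\|\lesssim\|w\|_k,\label{e1}\\
d^k|\nabla^kKw|\lesssim d^{-1/2}\min\{\|w\|_{X^k},(1+\delta d)^{\theta-3/2}\|w\|_{Y^k}\},\label{e2}\\
\|Kw\|_\infty^2\lesssim\delta^{1/2}\|\nabla Kw\|\,\|w\|_X,\label{e3}\\
|Kw|\lesssim\vartheta^{-1}(\delta r_0)^{-\vartheta}\,\delta\ell\,d^{-1/2}\|w\|_Z,\label{e4}\\
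\|P\dv F\|_k\lesssim\|hF/d\|+\|\dv F\|_k.\label{e5}
\end{gather}
If $\partial_tw+P(a\cdot\nabla w)=f$ with $a$ bounded, Lipschitz and divergence free, then
\begin{equation}\label{e6}
\tfrac d{dt}\|hw\|\lesssim\|h|a|w/d\|+\|hf\|.
\end{equation}
Estimates \eqref{e5} (for $k=0$) and \eqref{e6} also hold for $h_Z$,
with $\min(d,\ell)$ in place of $d$ and a constant $C\vartheta^{-C}$.
\end{lem}
\begin{proof}
The weight $(h/d)^2$ is comparable to $\delta d$ for $d\le R$, and to $\delta|x|$ or
$(\delta|x|)^{3-2\theta}$ at infinity. Since $\Gamma$ has codimension two,
it is an $A_2$ weight, uniformly in $\delta$.
The weight $(h_Z/\min(d,\ell))^2$ behaves like $\ell^{2\vartheta-3}$ near the origin
and has $A_2$ characteristic $O(1/\vartheta)$.
Calder\'on-Zygmund operators are bounded on the corresponding $L^2$ spaces,
with norm polynomial in the characteristic \cite{Bu}.

Let $\omega=\curl Kw$. Then $|\omega|=|\Psi|/r$, where the stream function $\Psi$
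vanishes on the axis and $|\nabla\Psi|=r|w|$.
We apply the Hardy-Poincar\'e inequality on the dyadic pieces of $\{d\ge R/10\}$,
and then the planar Hardy inequality in the cross sections of $\{d\le R/5\}$.
This gives $\|h\omega/d\|\lesssim\|hw\|$, hence $\|h\nabla Kw/d\|\lesssim\|hw\|$.
Hardy's inequality in the same two regions gives
$\|hf/d^2\|\lesssim\|h\nabla f/d\|$ for $f$ vanishing at infinity.
Interior elliptic estimates on balls of radius comparable to $d$ now yield \eqref{e1}.

Sobolev's inequality, planar for $d\le R/5$ and three dimensional elsewhere, gives \eqref{e2}.
In the same way Agmon's inequality bounds the oscillation of the cylindrical components
of $Kw$ on a shell $d\sim2^i$ by $2^{-i/4}(\delta^{1/2}\|\nabla Kw\|\|w\|_X)^{1/2}$.
Summing over $i$ gives \eqref{e3}.

By \eqref{e2}, it is enough to prove \eqref{e4} for $|x|\le R/10$.
Since $w$ is odd, we may use the kernel $(|x-x'|^{-1}-|x+x'|^{-1})/8\pi$.
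By Cauchy-Schwarz, the ball $|x'|\le2\ell(x)$ contributes at most
$C\delta^{3/2}\ell(x)(\delta r_0)^{-\vartheta}\|w\|_Z$.
Each shell $|x'|\sim2^i\in[2\ell(x),R/5]$ contributes at most
$C\delta^{3/2}|x|(\delta2^i)^{-\vartheta}\|w\|_Z$.
The remaining part of $Kw$ is odd and harmonic in $|x|<R/5$,
and is estimated by \eqref{e2} and the gradient bound for harmonic functions.

Finally, $p=K\dv\dv F$ satisfies $\|hp/d\|\lesssim\|hF/d\|$,
and interior estimates give \eqref{e5}.
For \eqref{e6}, multiply the equation by $h^2w$ and use $|\nabla h|\lesssim h/d$,
together with this bound on $p$ for $F=a\otimes w$.
\end{proof}

We use $\delta=0$ to denote the planar case, with $d=1+|y|$ and $h_X=d^{3/2}$ on $\R^2$.
There $Kw$ is the solution vanishing at infinity,
and the estimates in $X^k$ hold with the same proofs.

\section{The linear model}
At small scales, \eqref{LA} is close to $\partial_tv+P(Kv\cdot\nabla v)=0$.
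We call \emph{vortex} a divergence free field $U\in C_c^\infty(\R^2)$ such that,
with $V=-\Delta U$, we have $U\cdot\nabla V=-\nabla p_0$ for some $p_0\in C_c^\infty$.
Radial fields $f(|y|)y^\perp$ are vortices,
and so are sums of vortices with disjoint supports.

Near the upper circle of $\Gamma$ we use the coordinates
\[
y=\big((r^2-R^2)/2R,\ x_3-R/\sqrt2\big),
\]
in which the volume element is $2\pi R\,dy$.
Fix a disc $\mathcal O$ containing the support of $U$.
A divergence free field on $\mathcal O$, read in these coordinates and extended oddly,
is a divergence free field on two solid tori.
In this way $U$ defines a field in $\mathcal S$, still called $U$, and we put $V=-\Delta U$.
Then $U\cdot\nabla V=-\nabla p_0+\delta f$, with $f$ odd, uniformly smooth
and supported in the tori.
We have $|\nabla^iPf|\lesssim d^{-2-i}(1+\delta d)^{-2}$, because $f$ has zero mean. Hence
\begin{equation}\label{res}
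\|P(U\cdot\nabla V)\|_{Y^k}\lesssim\delta^{1/2}.
\end{equation}

\subsection{The linearized operator}
Let $\mathcal B$ be the space of divergence free fields in $L^2(\mathcal O)$.
Let $Qw\in\mathcal B$ be the restriction of $Kw$ to $\mathcal O$,
and let $Jg=-P(g\cdot\nabla V)$. The linearized operator is
\[
Lw=-P\dv(U\otimes w+Kw\otimes V)=-P(U\cdot\nabla w)+JQw .
\]
By Lemma \ref{ell}, $\|Qw\|_{H^{k+2}}\lesssim\|w\|_{X^k}$ and $\|Jg\|_k\lesssim\|g\|_{H^k}$.
Let $S(t)$ be the unitary group generated by $-P(U\cdot\nabla)$.

\begin{lem}\label{group}
With constants that grow polynomially in $|t|$, uniformly for small $\delta\ge0$,
\[
\|S(t)f\|_0\lesssim\|f\|_0,\quad \|S(t)f\|_k\lesssim\|f\|_{k+1},\quad
\|QS(t)P\dv F\|_{\mathcal B}\lesssim\|h_XF/d\|.
\]
\end{lem}
\begin{proof}
We shall only use sums of disjoint radial vortices, so we assume $U$ of this form.
Its flow is a differential rotation in $y$, whose derivatives grow polynomially.
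Let $D_i(t)$ be the push forward of $\partial_i$ by this flow.
These fields commute with $\partial_t+U\cdot\nabla$.
The pressure of $w=S(t)f$ solves $-\Delta p=\dv(w\cdot\nabla U)$,
so $\|\nabla p\|_{H^i}\lesssim\|w\|_{H^i}$.
For a product $D$ of $k$ of the fields $D_i$,
\[
\tfrac12\tfrac d{dt}\|Dw\|^2=-\langle Dw,[D,\nabla]p\rangle+\langle[\dv,D]w,Dp\rangle
\le C(1+|t|)^C\|w\|_{H^k}\|w\|_{H^{k-1}}.
\]
By induction, $S(t)$ grows polynomially on every $H^k$.

The first bound follows from \eqref{e6} and the conservation of $\|w\|$.
The second follows from \eqref{e5} and $w=f-\int_0^tP\dv(U\otimes w)$.
For the third, let $g\in L^2$ be supported in the tori and put $\Phi=KPg$.
Then $\|\nabla^2\Phi\|\lesssim\|g\|$.
The case $t=0$, contained in the proof of Lemma \ref{ell},
gives $\|d^{-1/2}\nabla\Phi\|\lesssim\|g\|$ by duality.
Therefore $S(-t)\Phi-\Phi=\int_0^tS(-t')P(U\cdot\nabla\Phi)dt'$ grows polynomially in $H^1$.
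We conclude from $\langle g,KS(t)P\dv F\rangle=-\langle\nabla S(-t)\Phi,F\rangle$.
\end{proof}

Put $G(t)=QS(t)J$, a norm continuous family of compact operators on $\mathcal B$.
With hats denoting Laplace transforms, for $\Re\lambda>0$ we have
\begin{equation}\label{resolv}
(\lambda-L)^{-1}=\hat S+\hat SJ(1-\hat G)^{-1}Q\hat S .
\end{equation}
For each $\mu_0>0$, $\hat G\to0$ as $|\lambda|\to\infty$ in $\Re\lambda\ge\mu_0$.
So the spectrum of $L$ in this half plane consists of finitely many eigenvalues.
They are the points where $1-\hat G$ is not invertible, with the same finite multiplicities.
By the operator Rouch\'e theorem \cite{GS}, the total multiplicity inside a contour
is stable under perturbations of $\hat G$ which are small in norm on the contour.

Since $\hat G$ gains a derivative, generalized eigenvectors lie in every $X^k$ and $Y^k$,
and the resolvent acts on the scale $X^k$ with a fixed loss.
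The operator $L=L_U$ is linear in $U$. By the resolvent identity, its Riesz projections
therefore depend smoothly on $t$ along any line of vortices $U+tU'$.

\subsection{An unstable planar vortex}
In this subsection $\delta=0$. Put $\Sigma'=\operatorname{diag}(-\frac12,1)$ and
$g_0(y)=(\sqrt2y_2-y_1)(\sqrt2,1)$.

\begin{prp}\label{vortex}
There is a finite sum $U$ of disjoint radial vortices such that
$\Lambda=\max\Re\operatorname{spec}L>0$, and every eigenvalue with real part $\Lambda$
is algebraically simple and not real.
Moreover, its right and left eigenvectors $\varphi,\varphi^*$ satisfy
\begin{equation}\label{coupl}
\int\Sigma':(U\otimes\varphi+K\varphi\otimes V)\ne0,\qquad\langle\varphi^*,Jg_0\rangle\ne0 .
\end{equation}
\end{prp}
\begin{proof}
\emph{Step 1: instability.}
Consider first a shear flow $U(x)e_1$, where $x=y_2$.
Take a perturbation with $Kw=\nabla^\perp(\psi(x)e^{i(y_1-ct)})$ and $\Im c>0$.
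With $\Omega=U-c$, the linearized equation reads
\[
p=\Omega(\psi'-\psi''')+\Omega'''\psi,\qquad p'=\Omega(\psi-\psi'').
\]
Set $\xi_0=\psi/\Omega$, $\xi_1=\xi_0'$, $\xi_2=\Omega\xi_1'+3\Omega'\xi_1$
and $\xi_3=p+\Omega\psi'$. Then $\psi'=\Omega'\xi_0+\Omega\xi_1$ and
\[
\xi_1'=\frac{\xi_2-3\Omega'\xi_1}{\Omega},\qquad
\xi_2'=2\psi'-\frac{\xi_3}\Omega+\Omega'\xi_1',\qquad
\xi_3'=\Omega^2\xi_0+\Omega'\psi' .
\]
Take $U=\nu^{1/2}f(x/\nu)$, with $f\in C_c^\infty$ and $\int f'^2=1$.
As $\nu\to0$, $\Omega\to-c$ uniformly, $\Omega'\to0$ in $L^1$, and $\int\Omega'^2=1$.
So the transfer matrix across the layer converges, locally uniformly in $c$,
to the jump conditions
\[
[\xi_0]=[\xi_0']=0,\qquad[\xi_0'']=-3\xi_0'/c^2,\qquad[\xi_0''']=-\xi_0/c^2 .
\]
The decaying $C^1$ solutions off the layer are spanned by $(1+|x|)e^{-|x|}$ and $xe^{-|x|}$.
The limit matching determinant thus vanishes exactly when $(4c^2+1)(4c^2-3)=0$.
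By Hurwitz's theorem there is an eigenvalue $c$ near $i/2$ for a small $\nu$, which we fix.

Now take the radial vortex $U(|y|-m)y^\perp/|y|$ and the angular mode $m$.
The eigenvalue problem is a regular fourth order ODE in $x=|y|-m$.
As $m\to\infty$ its coefficients converge to those above.
The admissible solutions off the layer, spanned by $|y|^{\pm m}$ and $|y|^{2\pm m}$,
converge to the spans of $e^{\pm x}$ and $xe^{\pm x}$.
Hurwitz's theorem gives an unstable radial vortex.

Fix $\mu_0>0$ such that there are eigenvalues in $\Re\lambda>\mu_0$
and none on $\Re\lambda=\mu_0$.
From now on we consider only the former. All perturbations will be small enough
to preserve their total multiplicity and the open properties already obtained.

\emph{Step 2: perturbations at a distance.}
Write $K\varphi=\nabla^\perp\psi$.
A left eigenvector is the bilinear pairing with a smooth field
$\varphi^*=\nabla^\perp\psi^*$, and
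\[
\lambda\Delta^2\psi=\curl\dv(U\otimes\varphi+K\varphi\otimes V),\qquad
\lambda\Delta^2\psi^*=\Delta\curl(U\cdot\nabla\varphi^*)+\curl(\varphi^*_j\nabla V_j).
\]
The right hand sides have compact support and are orthogonal to $1,y_1,y_2,|y|^2$.
For $\psi$ this holds because $\int(U\otimes\varphi+K\varphi\otimes V)$ is symmetric.
For $\psi^*$ it holds because the infinitesimal translations and rotations of $V$
lie in $\ker L$.
With $\zeta=y_1+iy_2$, both functions are therefore, near infinity, sums of terms
\begin{equation}\label{multi}
a\bar\zeta\zeta^{-k-1}+a'\zeta\bar\zeta^{-k-1}+b\zeta^{-k}+b'\bar\zeta^{-k},\qquad k\ge0 .
\end{equation}
We discard the constant term. The coefficients $a,a'$ are nonzero multiples of the moments
\[
M_g(\varphi)=\int\nabla g:(U\otimes\varphi+K\varphi\otimes V)\ \text{ for }\psi,
\qquad\langle\varphi^*,Jg\rangle\ \text{ for }\psi^*,
\]
where $g=\nabla^\perp\zeta^{k+2}$ or $g=\nabla^\perp\bar\zeta^{k+2}$.

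Let $U'=\nabla^\perp\psi_0$ be supported outside a disc containing the support of $U$.
With $\{\cdot,\cdot\}$ the Poisson bracket, integration by parts gives
\[
\langle\varphi^*,L_{U'}\varphi\rangle
=\int\psi_0\big(\{\partial_k\Delta\psi,\partial_k\psi^*\}+\Delta\partial_k\{\psi,\partial_k\psi^*\}\big).
\]
We expand in $\partial=\partial_\zeta$ and $\bar\partial$, using that $\psi$ and $\psi^*$
are biharmonic there. The factor of $\psi_0$ becomes a nonzero multiple of
\begin{equation}\label{FF}
\mathcal F[\psi,\psi^*]=\partial^3\psi\,\bar\partial^3\psi^*
+3\partial^2\bar\partial\psi\,\partial\bar\partial^2\psi^*
+2\partial^3\bar\partial\psi\,\bar\partial^2\psi^*
+3\partial^2\psi\,\partial\bar\partial^3\psi^*-(\partial\leftrightarrow\bar\partial).
\end{equation}

\emph{Step 3: simplicity.}
Among the radial vortices under consideration, maximize the number of distinct eigenvalues,
and then minimize the sum of their geometric multiplicities.
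Both multiplicities are then locally constant along each radial line $U+tU'$.
So eigenvalues and eigenspaces are smooth in $t$, and for all right and left eigenvectors
\begin{equation}\label{der}
\langle\varphi^*,L_{U'}\varphi\rangle=\lambda'(0)\langle\varphi^*,\varphi\rangle .
\end{equation}
The operator $L$ preserves the angular modes and vanishes on the mode $0$.

Suppose that $\lambda$ is multiple within one mode.
Then this mode has nonzero eigenvectors with $\langle\varphi^*,\varphi\rangle=0$.
By \eqref{der}, the radial function $\mathcal F[\psi,\psi^*]$ vanishes near infinity.
Neither $\psi$ nor $\psi^*$ vanishes identically there, since they solve regular ODEs in $|y|$.
Up to conjugation, their leading terms are multiples of $\bar\zeta^a\zeta^{-j}$ and
$\zeta^b\bar\zeta^{-l}$. Here $a,b\in\{0,1\}$, $j=m-a\ge1$ and $l=m-b\ge1$.
For these monomials
\begin{gather*}
\mathcal F=j(j+1)l(l+1)\,c_{ab}\,|\zeta|^{-6}\psi\psi^*,\\
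c_{00}=(m+2)^2,\quad c_{10}=m(m+1),\quad c_{01}=m^2-1,\quad c_{11}=m^2-3m-1 .
\end{gather*}
This is never zero, a contradiction.

Next take $U'=\chi(|y|/D)y^\perp$, with a cutoff $\chi$ equal to $1$ near $0$.
If $\varphi$ has angular dependence $e^{-im\arg\zeta}$, the decay \eqref{multi} gives
$\langle\varphi^*,L_{U'}\varphi\rangle\to im\langle\varphi^*,\varphi\rangle$ as $D\to\infty$.
By \eqref{der}, $\lambda$ cannot belong to two modes.
So all eigenvalues are simple. They are not real, since conjugation exchanges the modes $\pm m$.

\emph{Step 4: the couplings.}
We now add, finitely many times, small radial vortices placed far away.
The functions $\psi,\psi^*$ remain nontrivial near infinity.
Suppose that $M_g(\varphi)=0$ for all the vortices obtained in this way,
where $g=\nabla^\perp f$ and $f=\zeta^l$ or $\bar\zeta^l$, $l\ge2$.
Solve $\tilde\varphi^*(\lambda-L)=M_g$ with $\langle\tilde\varphi^*,\varphi\rangle=0$.
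Differentiating $M_g(\varphi)=0$ gives $\langle g+\tilde\varphi^*,L_{U'}\varphi\rangle=0$.
The stream function of $\tilde\varphi^*$ is biharmonic and $O(|y|\log|y|)$ at infinity.
Since the centre and the profile of $U'$ are arbitrary,
\begin{equation}\label{van}
\mathcal F[\psi,f+\text{lower order terms}]=0\quad\text{near infinity}.
\end{equation}

Assume that both moments with $l=2$ always vanish.
The leading term \eqref{multi} of $\psi$ then has $k\ge1$.
By \eqref{van} with $f=\bar\zeta^2$ and $f=\zeta^2$, and by the third term of \eqref{FF},
it has $a=a'=0$.
Let $k$ be the least order that occurs among our vortices.
Then the moments with $l=k+2$ always vanish too.
At a vortex of order $k$, \eqref{van} with $l=k+2$ and the first term of \eqref{FF}
give $b=b'=0$. This is a contradiction.

The same argument applies to $\langle\varphi^*,Jg\rangle$.
One solves $(\lambda-L)\tilde\varphi=Jg$, obtains
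$\mathcal F[f+\text{lower order terms},\psi^*]=0$,
and uses the fourth term of \eqref{FF} instead of the third.

Treating the eigenvalues in turn, we reach a vortex for which every $\varphi$
and every $\varphi^*$ has a nonzero moment with $l=2$.
Rotate this vortex. Both $\Sigma'$ and $\nabla g_0$ have a nonzero symmetric trace free part.
So each quantity in \eqref{coupl} is a nonzero trigonometric polynomial in the angle,
and almost every angle will do.
\end{proof}

\subsection{Thin rings}
We fix this vortex. Let $n_0$ be the number of its eigenvalues with real part $\Lambda$
and positive imaginary part.
Fix $\Lambda_1\in(0,\Lambda)$ above all the other real parts of eigenvalues.
Put $\Sigma=\operatorname{diag}(-\frac12,-\frac12,1)$.

\begin{prp}\label{ring}
For small $\delta>0$, the operator $L$ on $\mathcal S\cap X$ has simple eigenvalues
$\lambda_1,\dots,\lambda_{n_0}$ converging to these planar ones,
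with eigenvectors $\varphi_i$ bounded in every $X^k$ and $Y^k$.
Identify $A\in E=\C^{n_0}$ with the field $\Re\sum A_i\varphi_i$,
and let $\Pi$ be the spectral projection onto $E$.
Then $\Pi$ is uniformly bounded, $|A|\simeq\|A\|_X\simeq\|QA\|_{\mathcal B}$, and:

i) The numbers $c_i=\delta\int\Sigma:(U\otimes\varphi_i+K\varphi_i\otimes V)$ and
$\beta_i=(\Pi Jg_0)_i$ have nonzero limits as $\delta\to0$.

ii) Let $\partial_tw-Lw+P(a\cdot\nabla w)=f$ in $\mathcal S$, with $a$ bounded and Lipschitz.
Put $\Phi=\|f\|_X+\|a/d\|_\infty\|w\|_X$. Then
\begin{gather*}
|(\partial_t-L)\Pi w-\Pi f|\lesssim\|a/d\|_\infty\|w\|_X,\\
\|(1-\Pi)w(t)\|_X\lesssim e^{\Lambda_1t}\|(1-\Pi)w(0)\|_X+\int_0^te^{\Lambda_1(t-t')}\Phi(t')\,dt'.
\end{gather*}

iii) For each $\mu_0>0$ and small $\delta$ there is a linear map $f\mapsto w$ solving
$\partial_tw-Lw=f$ on $[0,T]$, with $w(0)$ not prescribed, such that
\[
\sup_t\|w\|_{Y^k}\le C_{k,\mu_0,\theta}\,e^{\mu_0T}\sup_t\|f\|_{Y^{k+1}} .
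\]
\end{prp}
\begin{proof}
Let $g_\delta\rightharpoonup g$ in $\mathcal B$ as $\delta\to0$.
The fields $w_\delta=S(t)Jg_\delta$ are bounded in $X$.
In the coordinates $y$, any weak limit $w$ solves the planar equation
$\partial_tw+P(U\cdot\nabla w)=0$ with $w(0)=Jg$.
This is seen by testing with compactly supported divergence free fields.
By \eqref{e1} and \eqref{e2}, $Kw_\delta$ converges locally strongly to the planar field $Kw$.
Hence $G(t)$ converges in norm to the planar kernel.
By Lemma \ref{group}, $\hat G$ converges uniformly on each half plane $\Re\lambda\ge\mu_0>0$.

The operator Rouch\'e theorem now gives the eigenvalues
and the convergence of the residues of $(1-\hat G)^{-1}$.
By \eqref{resolv}, $Q\varphi_i$ and $\Pi J$ converge, and $|\Pi P\dv F|\lesssim\|h_XF/d\|$.
The convergence of $Q\varphi_i$ holds in every $H^k$, by interpolation.
So i) follows from \eqref{coupl}.
In the planar case, $QA=0$ implies $A=0$ on $\mathcal O$, hence $LA=0$ and $A=0$.
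This gives the equivalence of the norms.

The first estimate of ii) is now clear. For the second,
let $g(t)=Qe^{tL}(1-\Pi)P\dv F$ with $\|h_XF/d\|\le1$.
It solves $g=g_1+G*g$, where $g_1$ grows polynomially by Lemma \ref{group}.
Its Laplace transform $(1-\hat G)^{-1}\hat g_1$ has no pole in $\Re\lambda\ge\Lambda_1$,
and $(1-\hat G)^{-1}$ is uniformly bounded on $\Re\lambda=\Lambda_1$.
Plancherel's theorem bounds $e^{-\Lambda_1t}g$ in $L^2$,
and then the equation bounds it in $L^\infty$.

By \eqref{e1}, every $f\in\mathcal S\cap X$ equals $P\dv F$ with $\|h_XF/d\|\lesssim\|f\|_X$.
So Duhamel's formula gives the desired bound for $\|Qw'\|_{\mathcal B}$, where $w'=(1-\Pi)w$.
Moreover
\[
\partial_tw'+P((U+a)\cdot\nabla w')=JQw'+f',\qquad\|f'\|_X\lesssim\Phi .
\]
The $L^2$ energy estimate transfers the bound to $\delta^{1/2}\|w'\|$,
and then \eqref{e6} transfers it to $\|w'\|_X$.

For iii), decrease $\mu_0$ so that no planar eigenvalue has real part $\mu_0$.
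Extend $f$ by zero and put $w_1=\int_{-\infty}^tS(t-t')f\,dt'$.
By Fourier transform, solve $g=Qw_1+G*g$ on the whole line,
in $e^{\mu_0t}L^2(\R;\mathcal B)$.
Since $G$ gains a derivative, the same weighted bound holds for $g$ in $H^{k+1}$.
Then $w=w_1+\int_{-\infty}^tS(t-t')Jg\,dt'$ has the required properties.
\end{proof}

\section{The background flow}
We fix a small absolute constant $\mu$, then a small $\rho>0$ depending on the vortex,
and we set $\eta=\rho^2$. The parameter $\delta$ is chosen last. Define
\begin{gather*}
q=1-\eta,\qquad\eps=\delta^{1/\eta^2},\qquad\eps^\theta=\delta^\mu,\qquad
\eps^\vartheta=q^{1/2},\qquad M=30/\eta,\\
\tau=\Lambda^{-1}\log(1/\eps),\qquad T_*=3\Lambda^{-1}\log(1/\eps\delta),\qquad\Theta=T_*/\eta .
\end{gather*}

From now on, the constants in $\lesssim$ and $O(\cdot)$ are independent of
$\rho,\eta,\delta$ and of the levels defined below.
We write $f\pc g$ if $f\le\delta^{-C\mu}g$ for all small $\delta$, with $C$ absolute.
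This absorbs constants depending on $\eta$ and powers of $\log(1/\delta)$,
in particular $\Theta$ and $1/\vartheta$.
The symbol is used finitely many times, and we choose $\mu$ so that always $C\mu<1/100$.
Since $\Re\lambda_i\to\Lambda$,
\[
e^{\Lambda s}|A|\pc|e^{sL}A|\pc e^{\Lambda s}|A|\qquad(A\in E,\ |s|\le2\Theta).
\]

The equation $\partial_tv+P(Kv\cdot\nabla v)=0$ is invariant under
\[
v(t,x)=(q\eps)^{-j}v'(t/q^j,x/\eps^j).
\]
We call $v'$ the field $v$ \emph{in the units of level $j$},
and we denote its norms by $X_j$ and $Y_j$.
Let $\chi_j$ be a smooth radial cutoff which, in these units,
equals $1$ for $|x|\le R/20$ and $0$ for $|x|\ge R/10$.

We record how the levels interact, working in the units of level $j$.
Let $f\in\mathcal S$ belong to the larger level $j-k$, $k\ge1$,
with $X^1$ norm one in its own units. By \eqref{e2} and oddness,
\begin{equation}\label{out}
|Kf|\lesssim q^k\delta|x|\ \text{ everywhere},\qquad
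|Kf|\lesssim q^k\delta^{3/2}|x|\ \text{ on }\operatorname{supp}\chi_{j-k}.
\end{equation}
If its $X^{i+2}$ norm is one, then, since $|x|\lesssim Rd$,
\begin{equation}\label{out2}
d^{i-1}|\nabla^i(\chi_{j-k}Kf)|\lesssim q^k\delta^{1/2},\qquad
d^{i+1}|\nabla^i(\chi_{j-k}f)|\lesssim q^k\delta^{3/2}.
\end{equation}
Let instead $f$ belong to the smaller level $j+k$, with $Y^i$ norm one in its own units.
On $|x|\ge2R\eps^k$ we have
\begin{equation}\label{in}
\begin{split}
|x|^i|\nabla^iKf|&\pc\delta^{1/2}(\delta|x|)^{\theta-2}(\eps^{3-\theta}/q)^k,\\
\|(\delta|x|)^{5/2-\theta}|x|^i\nabla^if\|&\pc\delta\,(\eps^{3-\theta}/q)^k .
\end{split}
\end{equation}
These bounds are used through the following consequences of \eqref{e1} and \eqref{e5}:
\begin{equation}\label{prod}
\begin{split}
\|P\dv(a\otimes w)\|_k&\pc\|w\|_{k+1}\textstyle\sum_{i\le k+1}\|d^{i-1}\nabla^ia\|_\infty,\\
\|P\dv(Kw\otimes a)\|_k&\pc\|w\|_k\textstyle\sum_{i\le k+1}\|d^{i+1}\nabla^ia\|_\infty .
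\end{split}
\end{equation}
For $k=0$, the first sum may be replaced by $\|a/d\|_\infty+\|\dv a\|_\infty$.

\begin{prp}\label{back}
There are fields $v_j\in\mathcal S$, $j\ge0$, defined for $0\le t\le2\Theta q^j$
and extended by zero afterwards, with the following properties.
Put $F_{ij}=Kv_i\otimes v_j+Kv_j\otimes v_i$. On the interval of definition of $v_j$,
\begin{equation}\label{vj}
\partial_tv_j+P\dv\Big[Kv_j\otimes v_j+\sum_{i<j}\chi_iF_{ij}+(1-\chi_j)\sum_{l>j}F_{jl}\Big]=r_j .
\end{equation}
In the units of level $j$ we have $v_j=V+z_j$, with
\[
\|z_j\|_{Y^3}\pc\delta^{1/2},\qquad\|r_j\|_{Y^3}\le\eps^{2M},
\]
and $z_j$ is bounded in every $Y^k$, uniformly in $j$.
\end{prp}
\begin{proof}
Write \eqref{vj} as $\partial_tz_j-Lz_j=\mathcal N_j(z)+r_j$.
Let $|z|_k=\sup_{j,t}\|z_j\|_{Y^k}$, each level being measured in its own units.
We use \eqref{res} and \eqref{out2}--\eqref{prod}, and the fact that $V$ vanishes
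on the support of the cutoff of its level. If $|z|_{k+3},|z'|_{k+3}\le1$, we obtain
\begin{gather*}
|\mathcal N(0)|_k\pc\delta^{1/2},\\
|\mathcal N(z)-\mathcal N(z')|_k\pc(\delta^{1/2}+|z|_{k+3}+|z'|_{k+3})|z-z'|_{k+3}.
\end{gather*}
Choose $\mu_0$, independent of $\delta$, with $e^{2\mu_0\Theta}\le\delta^{-\mu}$.
Let $\mathcal R$ be the map of Proposition \ref{ring} iii) on $[0,2\Theta]$.
Define $z^{(0)}=0$ and $z_j^{(n+1)}=\mathcal R\mathcal N_j(z^{(n)})$.
For fixed $n$ and $k$, induction gives
$|z^{(n+1)}-z^{(n)}|_k\pc\delta^{1/2+n/3}$.
The residual of $z^{(n+1)}$ is $\mathcal N(z^{(n)})-\mathcal N(z^{(n+1)})$.
It is below $\eps^{2M}$ after a number of steps which does not depend on $\delta$.
\end{proof}

Our initial velocity is
\begin{equation}\label{datum}
v^{0}=\sum_{j\ge0}v_j(0).
\end{equation}
For $s\ge0$ its $j$-th term has $H^s$ norm at most $C_\delta(\eps^{1/2-s}/q)^j$.
Given $s<1/2$, we thus have $v^{0}\in H^s$ for small $\delta$.
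By \eqref{in}, $v^{0}$ belongs to $Y$ and is smooth outside the origin.

\section{The nonlinear model}
\subsection{The equations of the single levels}
Fix an integer $N$ and a \emph{seed} $A\in E$ with $|A|=\delta^2\eps^2$,
regarded as a field of level $N$. With a radial mollifier $\phi_\nu$, consider
\begin{equation}\label{reg}
\partial_tv+P(u\cdot\nabla v)=0,\qquad u=\phi_\nu*(\kappa^2-\Delta)^{-1}v,\qquad v(0)=v^{0}+A .
\end{equation}
All derivatives of $u$ are bounded in terms of $\|v\|$, which is conserved.
An $H^{-1}$ estimate for differences then gives a unique global solution,
depending continuously in $H$ on the seed. It stays in $\mathcal S\cap Y$, by \eqref{e6}.

Put $e=u-Kv$. By Cauchy-Schwarz in Fourier space and oddness,
\[
|e(x)|\lesssim(\kappa^{1/2}|x|+\nu^{1/2})\|v\| .
\]
We fix $\kappa>0$ independent of $N$, and $\nu=\nu_N\to0$, such that
$|e|\le\eps^{3M}(|x|+\eps^{N+1})$.

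We now split $v$ among the levels. Use the notation
\begin{gather*}
I_j=v-\sum_{i\le j}(v_i+w_i),\qquad W_j=w_j+I_j=I_{j-1}-v_j,\\
o_j=e+\sum_{i<j}Kw_i,\qquad\bar v_j=\sum_{i<j}\chi_iv_i,\qquad v_{>j}=\sum_{l>j}v_l .
\end{gather*}
For $j=0,\dots,N$ in turn, $w_j$ is defined on $[0,2\Theta q^j]$ by
\begin{multline}\label{wj}
\partial_tw_j+P\dv\big[u\otimes w_j+Kw_j\otimes(v_j+\bar v_j)\\
+\big(o_j+(1-\chi_j)K(I_j-v_{>j})\big)\otimes v_j\big]=-r_j ,
\end{multline}
with $w_N(0)=A$ and $w_j(0)=0$ for $j<N$.
This is a linear transport equation with a bounded perturbation in $Y$.
By uniqueness, its solution depends weakly continuously on the seed.
So $\Pi w_j(t)$ is jointly continuous in $t$ and in the seed.
Subtracting \eqref{vj} and \eqref{wj} from \eqref{reg}, we find by induction on $j$
\begin{gather}
\partial_tI_j+P\dv\Big[u\otimes I_j+KI_j\otimes\bar v_{j+1}
-\sum_{i\le j}(1-\chi_i)Kv_i\otimes v_{>j}\Big]=0,\label{Ij}\\
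\partial_tW_j+P\dv\big[u\otimes W_j+KW_j\otimes(v_j+\bar v_j)\big]=\tilde r_j,\label{Wj}
\end{gather}
where
\[
\tilde r_j=-r_j+P\dv\Big[(1-\chi_j)\sum_{l>j}F_{jl}
+\sum_{i<j}(1-\chi_i)Kv_i\otimes v_{>j}-o_j\otimes v_j\Big].
\]

\subsection{The cascade}
We shall construct times $t_N<\dots<t_0$, starting from $t_{N+1}=-q^N\tau$, such that
\begin{equation}\label{times}
2\tau\le T_n:=q^{-n}(t_n-t_{n+1})\le T_* .
\end{equation}
In particular $t_n\le\Theta q^n$.
We call $[t_{n+1},t_n]\cap[0,\infty)$ the \emph{stage $n$}.
In this stage we put $s=q^{-n}(t-t_{n+1})$, and we denote by $Z_j$
the norm $Z$ in the units of level $j$, with $r_0=R\eps^{n+1-j}$.
This norm decreases from one stage to the next.

Let $\eps_*=\eps^3\delta^{-2}$, and define $\Lambda'$ by $e^{\Lambda'T_*}=1/\eps_*$.
Then $\Lambda'\ge(1-2\eta^2)\Lambda$. In stage $n$, for $0\le j\le n$, set
\[
b_j(t)=\eps_*^{\,n+1-j}e^{\Lambda's}+\eps^M\exp(2\Lambda q^{-j}t),\qquad b_{-1}=0 .
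\]
These functions jump upwards between stages. For $j<n$ and $t'\le t$ we have
\begin{equation}\label{b1}
b_j(t)\le2\eps_*,\qquad b_j(t')\le b_j(t)\exp\big(-(1+\tfrac\eta2)\Lambda q^{-j}(t-t')\big).
\end{equation}
Moreover,
\begin{equation}\label{b2}
b_j\le b_{j+k}\le2\eps_*^{-k}b_j\qquad(j+k\le n).
\end{equation}
Indeed, if $q^{-j-k}t\le\Theta/8$, the ratio of the second terms is at most $\eps^{-k}$.
Otherwise $n-j-k\le3/\eta$. The second term of $b_{j+k}$, which never exceeds $\eps^{22/\eta}$,
is then smaller than the first.

\begin{prp}\label{casc}
For $n=N,\dots,0$ there are times $t_n$ satisfying \eqref{times} and vectors $A_n\in E$
with $|A_n|=\rho$, all continuous in the seed, with the following properties. In stage $n$,
\begin{equation}\label{B}
\begin{gathered}
\|w_j\|_{Z_j}\le b_j\quad(j<n),\qquad\|I_n\|_{Y_{n+1}}\le\delta^{-1/10},\\
\|w_n\|_{X_n}\le1,\qquad\|w_n\|_{Z_n}\le\delta^{-1/10}\min(1,b_n/\delta).
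\end{gathered}
\end{equation}
With $A_n(s)=e^{(s-T_n)L}A_n$, we have for $\tau\le s\le T_n$
\begin{equation}\label{G1}
\|w_n-A_n(s)\|_{X_n}\lesssim|A_n(s)|^2+\delta^{1/10}|A_n(s)| .
\end{equation}
For $T_n-\tau/4\le s\le T_n$, \eqref{G1} holds also with $W_n$ in place of $w_n$, and
\begin{equation}\label{G2}
\|W_n\|_{Y_n}\pc e^{\Lambda(s-T_n)} .
\end{equation}
Finally, let $D=\operatorname{diag}(\beta_ic_i/\lambda_i^2)$.
There is an absolute constant $C_0\neq0$ such that, for $n<N$,
\begin{equation}\label{G3}
A_n(0)=\frac{C_0\delta^2\eps^3}{q\eta}\big(DA_{n+1}+O(\eta)\big).
\end{equation}
\end{prp}
\begin{proof}
Assume the statement for the previous stages.
Then \eqref{B} holds at the beginning of stage $n$,
by \eqref{G2} at level $n+1$ or by the choice of the data.
We assume \eqref{B} up to a time $t$, with the constants doubled, and we improve it.
This is done first for $s\le\tau$, and then up to the time $T_n$ defined in Step 5.

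\emph{Step 1: the coefficients.}
In the units of level $j\le n+1$, estimates \eqref{out} and \eqref{out2} give
\begin{equation}\label{c1}
\sum_{i<j}|Kv_i|\pc\delta d,\qquad d|\bar v_j|+d^2|\nabla\bar v_j|\pc\delta^2 .
\end{equation}
Apply \eqref{e4} to $w_{j-k}$ with $r_0=R\eps^k$.
The loss $(\delta r_0)^{-\vartheta}=q^{-k/2}$ is beaten by the factor $q^k$
from the change of units. Hence
\begin{equation}\label{c2}
\|o_j/d\|_\infty\pc\delta^{1/2}\max_{i<j}\|w_i\|_{Z_i}+\eps^{2M}.
\end{equation}
Let $j\le n$ and $a=(1-\chi_j)K(I_j-v_{>j})$. We have
\[
I_j-v_{>j}=\sum_{j<i\le n}w_i+I_n-v_{>n}.
\]
By \eqref{in}, \eqref{b2} and \eqref{B}, the quantity $\|a/d\|_\infty+\|\dv a\|_\infty$
is $\pc\delta^{7/5}b_j$ if $j<n$, and $\pc\delta^{2/5}\eps^3$ if $j=n$.
Also $\|KI_j\|_\infty\le\eps^{1/2}$.
So in the units of level $j$, equation \eqref{wj} takes the form
\[
\partial_tw_j-Lw_j+P((u-U)\cdot\nabla w_j)=f,
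\]
where
\begin{equation}\label{c3}
\|(u-U)/d\|_\infty\lesssim\|w_j\|_X+\delta^{1/3},\qquad
\|f\|_X\lesssim\delta^{1/3}\|w_j\|_X+f_j .
\end{equation}
Here $f_j=\delta^{1/3}b_j$ for $j<n$, and $f_n=\delta^{1/3}(\eps^3+b_{n-1})$.

We next pass from $X$ to $Z$. In the original units,
\[
|u|\pc\delta^{9/10}q^{-n}(|x|+R\eps^{n+1})\qquad\text{on the whole of }[0,t].
\]
This follows from \eqref{e4} and \eqref{out} for the levels up to $n$,
and from \eqref{e2} for the smaller ones.
Apply \eqref{e6} with the weight $h_Z$ of the present stage.
On $\{d\ge R/5\}$ we have $\min(d,\ell)\simeq\ell$.
So this region contributes a Gronwall rate whose integral over $[0,t]$ is $\pc\delta^{9/10}$.
On $\{d\le R/5\}$ we have $h_Z\simeq h_X$.
The other terms of \eqref{wj} have $Z$ norm $\pc\|w_j\|_X+\delta^2\|w_j\|_Y+f_j$.
Near the origin this uses \eqref{e5} and the pointwise bounds \eqref{e2} for $v_j$ and $r_j$.
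Therefore
\begin{equation}\label{XZ}
\|w_j(t)\|_{Z_j}\pc\|w_j(0)\|_{Z_j}+\sup_{t'\le t}\big(\|w_j\|_{X_j}+f_j\big),
\end{equation}
where $f_j(t')$ refers to the stage containing $t'$.

\emph{Step 2: the larger levels.}
Let $j<n$. Apply Proposition \ref{ring} ii) from time $0$, with \eqref{c3}.
By \eqref{b1}, $b_j$ grows faster than any mode of level $j$.
Hence $\|w_j\|_{X_j}\pc\delta^{1/3}b_j$.
By \eqref{XZ} the same bound holds in $Z_j$, which improves \eqref{B}.

\emph{Step 3: the destabilized level.}
We show that $I=I_n$ satisfies, in the units of level $n+1$,
\begin{equation}\label{debris}
\|I\|_X\lesssim(1+s)^6,\qquad\|I\|_Y\pc1 .
\end{equation}
It is essential that the first constant does not depend on $\eta$.
At the beginning of the stage, $\|I\|_X\lesssim1$ and $\|I\|_Y\pc1$.
By \eqref{Ij}, \eqref{B}, \eqref{c1} and \eqref{c2},
\[
\partial_tI+P((KI+a)\cdot\nabla I)=f,\qquad\|a/d\|_\infty+\|f\|_Y\le\delta^{1/3}.
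\]
The stage has length $O(T_*)$, so $\delta^{1/2}\|I\|\lesssim1$ throughout it.

Let $\omega=\curl KI$. Since there is no swirl,
\[
\int(KI\cdot\nabla KI)\cdot I=-\int(\omega\cdot\nabla KI)\cdot\omega=-\int|\omega|^2\frac{(KI)_r}r .
\]
This is $O(\|I\|_X^3)$. On $\{d\le R/5\}$ we use $1/r\lesssim\delta$,
$\delta\|\omega\|^2\lesssim\|I\|_X^2$ and \eqref{e2}.
Elsewhere we use $|(KI)_r|/r\le|\nabla KI|$, \eqref{e1} and Sobolev's inequality. Thus
\[
\Big|\frac d{dt}\,\delta\|\nabla KI\|^2\Big|
\lesssim\delta\|I\|_X^3+\delta^{1/3}(1+\|I\|_X^2)\lesssim\delta^{1/10},
\]
and $\delta^{1/2}\|\nabla KI\|\lesssim1$ as well.
Now \eqref{e3} gives $\|KI\|_\infty\lesssim\|I\|_X^{1/2}$,
and H\"older's inequality gives $\|h_XI/d\|\lesssim\|I\|_X^{1/3}$.
By \eqref{e6} and \eqref{e2},
\[
\tfrac d{dt}\|I\|_X\lesssim\|I\|_X^{5/6}+1,\qquad\tfrac d{dt}\|I\|_Y\pc\|I\|_X^2+1 .
\]
This proves \eqref{debris}.

\emph{Step 4: transmission to level $n$.}
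This step is omitted for $n=N$.
We work in the units of level $n$, for $-\tau/8\le s\le\tau$, with $\ell=|x|+\eps R$. Put
\[
W=W_{n+1},\qquad\mathcal E(s)=\eps^3\min(1,e^{\Lambda s}).
\]
By \eqref{G2} and \eqref{debris}, $\|W\|_{Y_{n+1}}\pc\min(1,e^{\Lambda s/q})$.
By \eqref{in}, on $|x|\ge2\eps R$ we get
\begin{equation}\label{Wfar}
\|(\delta|x|)^{5/2-\theta}W\|\pc\delta\mathcal E,\qquad
|KW|\pc\delta^{1/2}(\delta|x|)^{\theta-2}\mathcal E .
\end{equation}
Cauchy-Schwarz also gives $\int_{|x|\le2\eps R}|W|\pc\mathcal E/(\eps\delta)$.

In this time window $\|w_n\|_{Z_n}\le\eps^{3/2}$ and $b_{n-1}\le\eps^4$.
Hence $\|\tilde r_{n+1}\|_{Y_{n+1}}\le\eps$.
Recall that $\eps^\eta=\delta^{1/\eta}$.
It follows that $\tilde r_{n+1}$ and the initial value $W(-\tau/8)$ satisfy \eqref{Wfar}
with an extra factor $\delta^{10}$. They are absorbed in the errors below.
In the same way, \eqref{b1} gives $\|w_n\|_X\le\delta^{10}\mathcal E$ at $s=-\tau/8$.

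\emph{The stress.} The tensor in \eqref{Wj} is $F=F^{\rm in}+F^{\rm out}$, where
\[
F^{\rm in}=KI_n\otimes I_n-Kv_{n+1}\otimes v_{n+1},\qquad
F^{\rm out}=(U+a)\otimes W+KW\otimes\bar v_{n+1},
\]
and $a=u-KI_n-U$. By \eqref{e2}, \eqref{e4} and \eqref{out},
$|\bar v_{n+1}|\pc\delta^3$ and
\[
|a|\pc\begin{cases}\delta^{1/2}&\text{if }d\le R/20,\\
\delta|x|&\text{if }|x|\ge R/10\eps,\\ \delta^2\ell&\text{elsewhere.}\end{cases}
\]
Define $\Xi(s)=\delta\int\Sigma:F^{\rm in}$, computed in the units of level $n+1$.
By \eqref{e1},
\begin{equation}\label{bil}
\delta\int|Kw||w'|\lesssim\|w\|_X\|w'\|_X ,
\end{equation}
so $\eps^3|\Xi|\pc\mathcal E$. Let $\mathsf B=\{|x|\le R/40\}$.
By scaling and \eqref{in}, both $\int|x||F^{\rm in}|$ and $\|F^{\rm in}\|_{L^2(\mathsf B^c)}$
are at most $\eps^{1/2}\mathcal E$. The bounds above then give
\begin{gather}
\int_{\mathsf B}|F^{\rm out}|\pc\mathcal E,\qquad
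\int_{\mathsf B}|x||F|\pc\delta^{-1/2}\mathcal E,\label{F1}\\
\|F\|_{L^2(\mathsf B^c)}\pc\delta^2\mathcal E+\delta^{1/2}\|W\|_{L^2(d\le R/20)}
+\|W\|_{L^2(\operatorname{supp}U)}\pc\delta\mathcal E .\label{F2}
\end{gather}
By symmetry, $\int_{\mathsf B}F$ is a multiple of the identity plus $-\dot m\Sigma$.
Here we take $m(-\tau/8)=0$, and
\begin{equation}\label{m}
|\dot m+\tfrac23q^{-2}\delta^{-1}\eps^3\Xi|\pc\mathcal E,\qquad|m|\pc\delta^{-1}\mathcal E .
\end{equation}

\emph{The far field.} Let $\delta_0$ be the Dirac mass and $p^\natural=K\dv\dv(\Sigma\delta_0)$.
The pressure in \eqref{Wj} is $p=K\dv\dv F$.
By Taylor's formula for the kernel, \eqref{F1} and \eqref{F2},
\[
\|p+\dot mp^\natural\|_{L^2(d\le R/10)}\pc\delta\mathcal E .
\]
On $\{d\le R/10\}$, the field $W'=W-m\nabla p^\natural$ solves
\[
\partial_tW'+u\cdot\nabla W'+\nabla(p+\dot mp^\natural)
=\tilde r_{n+1}-m\,u\cdot\nabla\nabla p^\natural-KW\cdot\nabla(v_{n+1}+\bar v_{n+1}).
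\]
The right hand side has $L^2$ norm $\pc\delta^{5/2}\mathcal E$ there.
We make an energy estimate with a cutoff equal to $1$ on $\{d\le R/20\}$
and supported in $\{d\le R/10\}$.
Its gradient is $O(\delta)$, so $\|W'\|_{L^2(d\le R/20)}\pc\delta^2\mathcal E$.
Since $|m\nabla p^\natural|\pc\delta^3\mathcal E$ on this set, \eqref{F2} improves to
\begin{equation}\label{F3}
\|F\|_{L^2(\mathsf B^c)}\pc\delta^2\mathcal E .
\end{equation}

Now apply $K$ to \eqref{Wj} and integrate in time.
On $\mathsf B$ we use Taylor's formula for the Stokes kernel and \eqref{F1}.
On $\mathsf B^c$ we use Sobolev's inequality and \eqref{F3}.
For $|x|\ge R/20$ we obtain
\[
K(I_n-v_{>n})=K(W-v_{>n+1})=mg+g_1+g_2,
\]
where $\|g_1\|_\infty\pc\delta^{5/2}\mathcal E$, $\|g_2\|_{L^6}\pc\delta^2\mathcal E$ and
\[
g=KP\dv(\Sigma\delta_0)=-\frac3{8\pi}\frac{(x_3^2-r^2/2)\,x}{|x|^5}.
\]
The circles $\Gamma$ were placed on the cone where $g$ vanishes.
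Thus $|g|\lesssim\min(\delta^3d,|x|^{-2})$ for $|x|\ge R/20$.
On $\mathcal O$ we have $g=C_1\delta^3g_0+O(\delta^4)$, with $C_1\ne0$ absolute.

By \eqref{e2} and \eqref{e5}, for divergence free $a$ and $w\in\mathcal S$,
\[
\|P\dv((1-\chi_n)a\otimes w)\|_X\lesssim\delta^{1/2}\|d^{-2}a\|_{L^2(|x|\ge R/20)}\|w\|_{X^3}.
\]
We have $\|d^{-2}\|\lesssim\delta^{-1/2}$ and $\|d^{-2}\|_{L^3}\lesssim\delta^{-1/3}$.
Apply the inequality to the pairs $(g_1+g_2,v_n)$ and $(mg,z_n)$.
The force $f$ of Step 1, for $j=n$, then satisfies
\begin{equation}\label{force}
\|f-C_1\delta^3mJg_0\|_X\pc\delta^{13/6}\mathcal E+\delta^{1/3}\|w_n\|_X .
\end{equation}

\emph{The resonance.}
Proposition \ref{ring} ii), \eqref{c3}, \eqref{force} and Gronwall's lemma give
\begin{equation}\label{wn}
\|w_n\|_X\pc\delta^2\eps^3e^{\Lambda s},\qquad\|(1-\Pi)w_n(\tau)\|_X\le\delta^3\eps^2 .
\end{equation}
The second bound uses $\eps^{1-\Lambda_1/\Lambda}\le\delta^{10}$ for the leading part of $f$.
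The terms proportional to $\delta^{1/3}\|w_n\|_X$ add at most $\delta^{9/4}\eps^2$ to it.
From now on we use \eqref{wn} only in the resulting form
\begin{equation}\label{wn2}
\|w_n\|_X\pc\delta^2\eps^3e^{\Lambda s},\qquad\|(1-\Pi)w_n(\tau)\|_X\lesssim\delta^{9/4}\eps^2 .
\end{equation}

Define $A_n(s)=e^{(s-\tau)L}\Pi w_n(\tau)$.
Integrate the equation for $\Pi w_n$, integrate by parts in time, and use \eqref{m}.
For the $i$-th component this gives
\[
A_n(0)_i=-\frac{2C_1\delta^2\eps^3}{3q^2}
\Big(\frac{\beta_i}{\lambda_i}\int_{-\tau/8}^\tau e^{-\lambda_is}\Xi(s)\,ds+O(\delta^{1/10})\Big).
\]
For $s\ge0$, \eqref{debris} and \eqref{bil} give $|\Xi|\lesssim(1+s)^{12}$.
This part of the integral is $O(1)$.
For $s\le0$, \eqref{G1} for $W_{n+1}$ and \eqref{bil} give
\[
\Xi(s)=\Re\sum_lc_l(A_{n+1})_l\,e^{\lambda_ls/q}
+O\big(\rho^2e^{3\Lambda s/2}+\delta^{1/20}e^{\Lambda s}\big).
\]
The error contributes $O(1)$. So do the exponents $\bar\lambda_l/q$, and $\lambda_l/q$ with
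$l\ne i$, because the planar eigenvalues and their conjugates are distinct.
The remaining term is resonant, as $\lambda_i/q-\lambda_i=\eta\lambda_i/q$. It contributes
\[
\frac{q\,c_i(A_{n+1})_i}{2\eta\lambda_i}\big(1-e^{-\eta\lambda_i\tau/8q}\big).
\]
The last exponential tends to $0$ with $\delta$. This proves \eqref{G3}.

\emph{Step 5: growth.}
Since $\eta=\rho^2$ and $D^{-1}$ is bounded, the error in \eqref{G3}
is at most $|DA_{n+1}|/2$. Thus
\[
\delta^2\eps^2\pc|A_n(\tau)|\pc\delta^2\eps^2 .
\]
For $n=N$ the same is true, with $A_N(\tau)$ equal to the seed.
The function $|A_n(s)|$ is strictly increasing.
Define $T_n$ by $|A_n(T_n)|=\rho$, and set $A_n=A_n(T_n)$.
These are continuous in the seed, and \eqref{times} holds.

At $s=\tau$ we have $\|w_n-A_n(\tau)\|_X\le\delta^{1/10}|A_n(\tau)|$, by \eqref{wn2}.
As long as $\|w_n-A_n(s)\|_X\le|A_n(s)|$, the quantity $\Phi$ of Proposition \ref{ring} ii)
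is $\lesssim|A_n(s)|^2+\delta^{1/3}|A_n(s)|$.
Now $|A_n(s)|^2$ grows at rate at least $3\Lambda/2$,
while all modes grow at rate at most $5\Lambda/4$.
That proposition therefore gives \eqref{G1}.
For small $\rho$ this closes the estimate up to $T_n$.

By \eqref{XZ}, \eqref{wn2} and \eqref{G1}, throughout the stage
\[
\|w_n\|_{Z_n}\pc\eps_*+\delta^2\eps^3e^{\Lambda s}\pc\min(1,b_n/\delta).
\]
Here we used $e^{(\Lambda-\Lambda')T_*}=\delta^{-5}$.
With Steps 2 and 3, all of \eqref{B} is improved.
Finally, \eqref{debris} and scaling give
$\|I_n\|_{Y_n}\pc\eps^{1/2}\delta^{-3/2}\le\eps^{1/3}$.
This yields the statements on $W_n=w_n+I_n$.
\end{proof}

\subsection{Non-uniqueness}
We come to the main result.

\begin{thm}\label{main}
Let $\alpha>0$ and $0\le s<1/2$.
There exists $v_0\in H\cap H^s(\R^3)$, smooth outside the origin and with arbitrarily small
$H^s$ norm, with the following property. For every $T>0$, system \eqref{LA} has two
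energy controlled weak solutions with datum $v_0$ which differ on $[0,T]$.
\end{thm}
\begin{proof}
We first prove the result for the filter $(\kappa^2-\Delta)^{-1}$ and the datum \eqref{datum}.
Fix $n$ with $\Theta q^n\le T$, and let $N>n$.

Regard $A_N,\dots,A_n$ as maps from the sphere of the seeds to $E\setminus\{0\}$.
The map $A_N$ is homotopic to the inclusion.
By \eqref{G3}, each $A_j$ is homotopic to $A_{j+1}$:
the error is at most $|DA_{j+1}|/2$, and the complex linear group is connected.
Hence $B=e^{-q^{-n}t_nL}A_n$ has degree one, and $B/|B|$ is onto the unit sphere.
Choose two seeds for which $B^+$ and $B^-$ point in opposite directions.
Let $v^{N,\pm}$ be the corresponding solutions of \eqref{reg}.

We may assume $t_n^+\le t_n^-$.
By Proposition \ref{casc}, at time $t_n^+$ and in the norm $X_n$,
\[
w_n^+=A_n^++O(\rho^2),\qquad w_n^-=-\gamma A_n^++O(\rho^2),
\]
for some $\gamma\in[0,1]$. We take $\gamma=0$ if the second solution has not yet
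reached the time $s=\tau$ of stage $n$. For both solutions,
\[
u=\sum_{i\le n}Kv_i+Kw_n+o_n+KI_n .
\]
In the units of level $n$, the last two terms are $O(\eps^{1/2})$ on $\mathcal O$.
Since $\|QA\|_{\mathcal B}\simeq|A|$, we get
\begin{equation}\label{sep}
\sup_{t\le T}\|u^{N,+}-u^{N,-}\|_{L^2(|x|\le2R)}\ge c>0,
\end{equation}
with $c$ independent of $N$.

The fields $v^{N,\pm}$ are bounded in $H$ and uniformly Lipschitz in time with values in $H^{-1}$.
Along a subsequence they converge weakly in $H$, locally uniformly in time.
The fields $u^{N,\pm}$ then converge strongly in $L^2_{\rm loc}$, locally uniformly in time.
The seeds tend to zero in $H$, and the energy of \eqref{reg} is conserved.
So the two limits are energy controlled weak solutions with datum $v^{0}$.
They differ on $[0,T]$, by \eqref{sep}.

Finally, with $l=\kappa\sqrt\alpha$, the field $(\alpha/l)\,v(t,x/l)$ solves \eqref{LA}.
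The symmetry $v\mapsto\gamma v(\gamma t,x)$ makes the datum as small as we wish.
\end{proof}

\begin{remark}
The solutions are limits of energy conserving Leray regularizations,
whose data converge strongly in $H$.
We do not know whether the limits conserve energy.
\end{remark}

\section{The stochastic model}
Let $\mathsf W$ be a cylindrical Wiener process on $H$ and let $\sigma\ne0$.
In $\R^3$, the equation of \cite{BBF} reads
\begin{equation}\label{SLA}
dv+P\big(\big[(1-\alpha\Delta)^{-1}(v\,dt+\sigma\circ d\mathsf W)\big]\cdot\nabla v\big)=0 .
\end{equation}
It is understood in It\^o form. Let $P_\xi$ be the projection onto $\xi^\perp$.
The It\^o correction is the Fourier multiplier $-\gamma(\xi)$, where
\[
2\gamma(\xi)P_\xi=\int k(h,\xi)P_\xi P_{\xi-h}P_\xi\,dh,\qquad
k(h,\xi)=\frac{\sigma^2|P_h\xi|^2}{(2\pi)^3(1+\alpha|h|^2)^2}.
\]
The integral is scalar on $\xi^\perp$ by rotation invariance, and $\gamma\simeq|\xi|^2$.
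An energy controlled solution is an adapted, weakly continuous $H$-valued process
which solves the It\^o equation in $H^{-2}$ and satisfies $\|v(t)\|\le\|v_0\|$ a.s.

The next statement is the whole space version of the main theorem of \cite{BBF},
and the argument is theirs (see \cite{GL} for planar models).
We include it in order to compare the two equations on the same domain.

\begin{thm}\label{noise}
For every $v_0\in H$ and $T>0$, equation \eqref{SLA} has an energy controlled solution on
$[0,T]$, weak in the probabilistic sense and unique in law.
This applies to the data of Theorem \ref{main}, for which uniqueness fails when $\sigma=0$.
\end{thm}
\begin{proof}
Consider first the linear equation, without the term $v\,dt$.
After adding a viscosity it has a variational solution with $\|v(t)\|\le\|v_0\|$.
A weak limit gives an energy controlled strong solution.

Let $w$ be the difference of two such solutions, and put
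\[
B(\xi)=\int_0^Te^{-t}\,\mathbb E\,[\hat w(t,\xi)\hat w(t,\xi)^*]\,dt .
\]
It\^o's formula gives, for almost every $\xi$, the matrix inequality
\[
(1+2\gamma(\xi))B(\xi)\le\int k(h,\xi)P_\xi B(\xi-h)P_\xi\,dh .
\]
The largest eigenvalue $b$ of $B$ is integrable, and $B\le bP_\xi$.
Hence $b\lesssim(1+\alpha|\cdot|^2)^{-2}*b$, so $b$ is bounded and vanishes at infinity.
Moreover $b\le\frac{2\gamma}{1+2\gamma}\|b\|_\infty$. These facts force $b=0$.

By the Yamada-Watanabe theorem, the joint law of $(v,\mathsf W)$ is unique
for the linear equation.
The linear and nonlinear equations differ by the shift $\sigma^{-1}\int_0^tv\,dt'$ of $\mathsf W$.
The energy bound implies Novikov's condition for this shift, in both directions.
Girsanov's theorem transfers existence and uniqueness in law to \eqref{SLA}.
\end{proof}

\section{Appendix}
We show that the exponent $1/2$ in Theorem \ref{main} cannot be increased.

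\begin{thm}\label{ws}
Let $v_0\in H\cap H^s(\R^3)$ with $s>1/2$. There is $T>0$ such that all
energy controlled weak solutions of \eqref{LA} with datum $v_0$ coincide on $[0,T]$.
\end{thm}
\begin{proof}
We may assume $s<1$. For given $u$, the equation $\partial_tv+P(u\cdot\nabla v)=0$
conserves the $L^2$ norm, and amplifies the $H^1$ norm by at most
$\exp(C\int\|\nabla u\|_\infty)$. By interpolation the same bound holds in $H^s$.
In \eqref{LA} we have $\|\nabla u\|_\infty\lesssim\|v\|_{H^s}$.
So regularization gives a solution $\bar v\in L^\infty(0,T;H^s)$ for some $T>0$,
with $\bar u$ Lipschitz. In this proof the constants depend on $\alpha$, $T$ and $\bar v$.

Let $v$ be any energy controlled weak solution. Put $w=v-\bar v$, $a=u-\bar u$ and
\[
\mathsf x(t)=\sup_{t'\le t}\|a\|_{H^1},\qquad\mathsf y(t)=\sup_{t'\le t}\|w\| .
\]
Agmon's inequality gives $\|a\|_\infty\lesssim(\mathsf{xy})^{1/2}$.
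The mollified field $\bar v_\nu=\phi_\nu*\bar v$ satisfies
\[
\partial_t\bar v_\nu+P(\bar u\cdot\nabla\bar v_\nu)=f,\qquad
\|f\|+\|\bar v-\bar v_\nu\|+\nu\|\nabla\bar v_\nu\|\lesssim\nu^s,
\]
by the usual commutator estimate.
Test the equation for $v$ with $\bar v_\nu$ and use the energy inequality. We obtain
\[
\|v-\bar v_\nu\|^2(t)\le\|v_0-\bar v_\nu(0)\|^2
-2\int_0^t\langle v-\bar v_\nu,\,f+a\cdot\nabla\bar v_\nu\rangle\,dt' .
\]
Thus $\mathsf y\lesssim\nu^s+\nu^{s-1}(\mathsf{xy})^{1/2}$ for all $\nu>0$.
The choice $\nu=(\mathsf{xy})^{1/2}$ gives $\mathsf y\lesssim\mathsf x^{s/(2-s)}$.
Since $s>1/2$ and $\mathsf x$ is bounded, $\mathsf y^3\lesssim\mathsf x$.

Now test the equation for $w$ with $a$:
\[
\frac12\frac d{dt}\big(\|a\|^2+\alpha\|\nabla a\|^2\big)
=\langle(\bar u+a)\cdot\nabla a,w\rangle+\langle a\cdot\nabla a,\bar v\rangle .
\]
We substitute $w=a-\alpha\Delta a$ and integrate by parts.
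The right hand side is bounded by a constant times
\[
\|\nabla\bar u\|_\infty\mathsf x^2+\|\nabla a\|_{L^3}^3+\|\bar v\|_{L^3}\mathsf x^2
\lesssim\mathsf x^2+(\mathsf{xy})^{3/2}\lesssim\mathsf x^2 .
\]
Gronwall's lemma gives $\mathsf x=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, Non-uniqueness of Leray solutions of the
forced Navier-Stokes equations, Ann. of Math. 196 (2022).
\bibitem{BBF} D. Barbato, H. Bessaih, B. Ferrario, On a stochastic Leray-$\alpha$ model of
Euler equations, Stochastic Process. Appl. 124 (2014); arXiv:1210.2165.
\bibitem{BN} R. Beekie, M. Novack, Non-conservative solutions of the Euler-$\alpha$ equations,
arXiv:2111.01027.
\bibitem{BT} D. W. Boutros, E. S. Titi, Onsager's conjecture for subgrid scale
$\alpha$-models of turbulence, arXiv:2207.03416.
\bibitem{Bu} S. M. Buckley, Estimates for operator norms on weighted spaces and reverse Jensen
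inequalities, Trans. Amer. Math. Soc. 340 (1993).
\bibitem{CHOT} A. Cheskidov, D. D. Holm, E. Olson, E. S. Titi, On a Leray-$\alpha$ model of
turbulence, Proc. R. Soc. A 461 (2005).
\bibitem{Ch} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with
unbounded vorticity, arXiv:2610.37653.
\bibitem{Co} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional
Euler equations with vorticity in $L^1\cap L^p$, Parts I and II,
arXiv:2610.30655 and arXiv:2611.10211.
\bibitem{GL} L. Galeati, D. Luo, Weak well-posedness by transport noise for a class of 2D fluid
dynamics equations, arXiv:2305.08761.
\bibitem{GS} I. C. Gohberg, E. I. Sigal, An operator generalization of the logarithmic residue
theorem and the theorem of Rouch\'e, Math. USSR Sb. 13 (1971).
\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations,
Comm. Pure Appl. Math. 53 (2000).
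\bibitem{HQSZ1} T. Y. Hou, X. Qin, P. Song, W. Zhang, A sharp uniqueness-nonuniqueness dichotomy
for neutral vortex arrays in 2D Euler equations, arXiv:2610.40552; Nonuniqueness of the 2D Euler
evolutions with $L^1\cap L^p$ vorticity, arXiv:2610.40553.
\bibitem{HQSZ2} T. Y. Hou, X. Qin, P. Song, W. Zhang, A viscous cascade construction of nonunique
Leray-Hopf solutions to the unforced 3D Navier-Stokes equations, arXiv:2611.06117.
\bibitem{HWY} T. Y. Hou, Y. Wang, C. Yang, Nonuniqueness of Leray-Hopf solutions to the unforced
incompressible 3D Navier-Stokes equation, arXiv:2509.25116.
\bibitem{leray} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace,
Acta Math. 63 (1934).
\bibitem{SW} J. Schindler, E. Wiedemann, The nonlocal-to-local limit for the inviscid
Leray-$\alpha$ equations, arXiv:2601.14813.
\bibitem{V} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations
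of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426 and arXiv:1805.09440.
\end{thebibliography}

\paragraph{Correction to Step 4 of Proposition \ref{casc}.}
The second inequality in \eqref{wn} bounds only the contribution of the initial value
and of the terms of \eqref{force} proportional to $m$ and $\mathcal E$.
The bound for the whole of $(1-\Pi)w_n(\tau)$ is \eqref{wn2}, which is the one used in Step 5.

\end{document}
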